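\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{float}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Monotone laps, the Maxwell point, and the snaking and stability of pulse solutions to the Swift-Hohenberg equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
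\maketitle

\begin{abstract}
In this paper, we prove that the quadratic-cubic Swift-Hohenberg equation exhibits homoclinic snaking and has infinitely many stable pulses. The proof makes no hypothesis about fronts and uses no computer assistance. Let the quadratic coefficient $\nu$ exceed the threshold $\sqrt{27/38}$ and avoid a certain discrete set. For $\nu\le\sqrt{9/2}$, the two curves of even pulses that emerge from the Turing bifurcation extend globally, and each crosses a fixed parameter interval infinitely many times. For $\nu\le\sqrt{15}$, there are infinitely many nonlinearly stable pulses at every parameter value in an open interval about the Maxwell point. The main obstacle is that the separatrix splitting behind these phenomena lies beyond all orders near the threshold. We overcome it by showing that the Maxwell roll is unique and nondegenerate, which allows us to detect the splitting at large amplitude and continue it analytically.
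\end{abstract}

\tableofcontents

\section{Introduction}\label{S:intro}

This paper concerns the global structure and the stability of pulse solutions to the Swift-Hohenberg equation
\begin{equation}\label{E:SH}
u_t=-(1+\partial_x^2)^2u-\mu u+\nu u^2-u^3,\qquad x\in\R,
\end{equation}
with $\mu,\nu>0$. It is the gradient flow of the energy
\[
\cE(u)=\int_\R\Big(\tfrac12u_{xx}^2-u_x^2+F(u)\Big)\,dx,\qquad F(u)=\tfrac12(1+\mu)u^2-\tfrac13\nu u^3+\tfrac14u^4 .
\]
Stationary solutions satisfy
\begin{equation}\label{E:ODE}
u''''+2u''+F'(u)=0,
\end{equation}
which conserves $\cH=u'u'''-\frac12(u'')^2+(u')^2+F(u)$. A pulse is a nonzero solution $\varphi$ of \eqref{E:ODE} that tends to zero as $|x|\to\infty$, and a roll is a nonconstant periodic solution.

The linearization about a pulse is $\mathcal L=-\partial_x^4-2\partial_x^2-F''(\varphi)$. Beck, Jaquette and Pieper \cite{BJP24} showed, under a nondegeneracy hypothesis, that its unstable eigenvalues are counted by conjugate points. These are the points $x_*$ for which some nonzero solution of $\mathcal Lv=0$ decays at $-\infty$ and has $v(x_*)=v'(x_*)=0$. In \cite{BJP25} they developed tools for carrying out this count with validated numerics, for a given pulse at given parameter values.

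Such computations test individual points of a much larger picture, known as homoclinic snaking \cite{WC99,BK06,BHL26}. When
\[
\nu>\nu_0:=\sqrt{27/38},
\]
two curves of even pulses bifurcate from $(u,\mu)=(0,0)$. Numerically, each curve turns back and forth across an interval of values of $\mu$ without end, while the pulses develop a longer and longer plateau of rolls. Infinitely many stable pulses are seen to coexist near the Maxwell point $\mu_M(\nu)$, at which the best roll has the same energy as the zero state (see Proposition \ref{P:Maxwell}). Pomeau \cite{Pom86} attributed this to the pinning of the fronts that join the rolls to zero.

We establish these phenomena for all $\nu$ in an explicit range, apart from an exceptional set $\cN$. This set is defined in \S\ref{S:split}, where we prove that
\[
\cN\subset(\nu_0,\sqrt{15}),\qquad \cN\cap[\nu_0+\varepsilon,\sqrt{15}]\ \text{ is finite for every }\varepsilon>0 .
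\]

\begin{theorem}[Snaking]\label{T:snake}
Let $\nu_0<\nu\le\sqrt{9/2}$ and $k\in\{0,1\}$. There is a continuous curve $\ell\mapsto(\varphi_\ell,\mu(\ell))\in H^4(\R)\times(0,\nu^2/4)$, $0<\ell<\infty$, of even pulses with $(-1)^k\varphi_\ell(0)>0$, which has the following properties.
\begin{enumerate}[(i)]
\item As $\ell\to0$, we have $\mu(\ell)\to0$ and $\|\varphi_\ell\|_{L^\infty}\to0$. As $\ell\to\infty$, we have $\|\varphi_\ell\|_{L^2}\to\infty$.
\item On $x\ge0$, the successive maxima of $\varphi_\ell$ are positive and decrease, and the successive minima are negative and increase.
\item If $\nu\notin\cN$, then
\[
0<\mu_-:=\liminf_{\ell\to\infty}\mu(\ell)<\limsup_{\ell\to\infty}\mu(\ell)=:\mu_+ .
\]
Thus the curve has infinitely many folds, and it contains infinitely many pulses for each $\mu\in(\mu_-,\mu_+)$. For each $\mu\in[\mu_-,\mu_+]$ there is a stationary front joining a roll to zero.
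\end{enumerate}
\end{theorem}

\begin{theorem}[Stable pulses]\label{T:stable}
Let $\nu_0<\nu\le\sqrt{15}$ and $\nu\notin\cN$. There are $\delta>0$ and $N_0$ such that, whenever $|\mu-\mu_M(\nu)|<\delta$, equation \eqref{E:SH} has even pulses $\varphi_N$, $N\ge N_0$, with $(-1)^N\varphi_N(0)>0$ and $\|\varphi_N\|_{L^2}\to\infty$. Each $\varphi_N$ is a local minimizer of $\cE$ in $H^2(\R)$, strict up to translation. It has no unstable eigenvalues and no conjugate points, and every solution of \eqref{E:SH} that starts sufficiently close to it in $H^2(\R)$ converges to one of its translates.
\end{theorem}

The bound $\nu\le\sqrt{9/2}$ says exactly that $F$ is positive away from zero for all $\mu>0$.

Our strategy is as follows. On the level set $\cH=0$, a solution is determined by its successive extrema, whose amplitudes satisfy an exact recurrence relation with a comparison principle. This keeps the envelope of the pulses monotone along each curve, and it forces the curve to be unbounded. If $\mu(\ell)$ had a limit, then at the limiting parameter every orbit in the stable manifold of the origin would be a front. Both theorems therefore reduce to excluding this coincidence of invariant manifolds.

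Near $\nu_0$ the coincidence holds to all orders in the normal form \cite{GL95,CK09}, so no finite expansion can exclude it. We show that it can only occur at the Maxwell point, and that the Maxwell roll is unique and hyperbolic for $\nu_0<\nu\le\sqrt{15}$. Coincidence is then an analytic condition on $\nu$. A comparison argument shows that it fails at $\nu=\sqrt{15}$, and hence it fails outside a discrete set.

Several of our tools are borrowed. The reduction to a monotone recurrence is due to van den Berg and Vandervorst \cite{vdBV02}; see also \cite{GvdBV03}. The continuation of analytic arcs is as in \cite{BT03}. Lemma \ref{L:Birkhoff} is a version of Birkhoff's theorem on invariant curves \cite{Bir22}, and \S\ref{S:stable} uses the methods of Aubry-Mather theory \cite{Ban88,Mat93}. The new ingredients are the link between snaking of the global curve and coincidence, the analysis of the Maxwell roll, and the continuation argument that excludes coincidence.

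Earlier rigorous results on snaking for \eqref{E:SH} are either conditional or computer-assisted. In \cite{BKLSW09,ABC19}, snaking is deduced from an assumed family of nondegenerate fronts, and in \cite{MS19} the stability of the pulses is deduced from that of the fronts. The closest result is that of van den Berg, Duchesne and Lessard \cite{vdBDL25}. They verified the hypotheses on the fronts with validated numerics at a particular value of the quadratic coefficient, which yields the part of the snake where the plateau is long. Computer-assisted stability proofs for individual localized solutions appear in \cite{Cad25}. The snaking region near $\nu_0$ was described by formal exponential asymptotics in \cite{CK09}. Peletier \cite{Pel01} proved that certain constrained minimizers for \eqref{E:ODE} approach a periodic profile. Stable solutions built from transitions between two constant states, which is a different mechanism, are studied in \cite{BGL97,KKV98}.

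\begin{remark}
We expect $\cN$ to be empty, but our method does not decide whether a prescribed $\nu<\sqrt{15}$ belongs to it. We also do not prove that the pulses of Theorem \ref{T:stable} lie on the curves of Theorem \ref{T:snake}, or that $\mu_M\in(\mu_-,\mu_+)$.
\end{remark}

The paper is organized as follows. In \S\ref{S:background} we set up the recurrence and parameterize the stable manifold. In \S\ref{S:branch} we construct the two unbounded curves. The Maxwell roll is analyzed in \S\ref{S:roll}. In \S\ref{S:split} we prove that $\cN$ is discrete and complete the proof of Theorem \ref{T:snake}. Finally, Theorem \ref{T:stable} is proved in \S\ref{S:stable}.

\section{Background: monotone laps and the stable manifold}\label{S:background}

Write
\[
F(u)=\tfrac12u^2\beta(u),\qquad \beta(u)=\beta_0+\tfrac12\big(u-\tfrac23\nu\big)^2,\qquad \beta_0=1+\mu-\tfrac29\nu^2 .
\]
We work in the parameter region $\Lambda=\{\mu>0,\ \nu>0,\ \beta_0>0\}$, where $F(u)>0$ for $u\ne0$. If $u'$ vanishes at both ends of an interval, then the action of $u$ on that interval is
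\begin{equation}\label{E:action}
\int\Big(\tfrac12(u'')^2-(u')^2+F(u)\Big)dx=\tfrac12\int\Big((u''+u)^2+(\beta(u)-1)u^2\Big)dx .
\end{equation}

\subsection{The action of a lap}

Call $u\in C^2[0,T]$ admissible if it goes from $-b$ to $a$, with $u'>0$ on $(0,T)$ and $u'(0)=u'(T)=0$. The length $T$ is free. A \emph{lap} is an admissible solution of \eqref{E:ODE} with $\cH=0$. Following \cite{vdBV02}, regard $z=(u')^{3/2}$ as a function of $u$. The action becomes
\[
\mathcal J(z)=\int_{-b}^a\Big(\tfrac29z_u^2-z^{2/3}+F(u)z^{-2/3}\Big)du .
\]
For $a,b\ge0$, let $h(a,b)$ be the infimum of $\mathcal J$ over nonnegative $z\in H^1_0(-b,a)$, with $h(0,0)=0$. Since our energy level contains an equilibrium, we include the proof of the properties that we need.

\begin{lemma}\label{L:lap}
Let $(\mu,\nu)\in\Lambda$.
\begin{enumerate}[(i)]
\item For $a,b>0$ there is exactly one lap from $-b$ to $a$. It is the only admissible function with action $h(a,b)$.
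\item For $a,b>0$, the lap and $h$ are analytic in $(a,b,\mu,\nu)$, and
\[
h_a=-u'''(T),\qquad h_b=-u'''(0),\qquad h_{ab}<0 .
\]
\item If $\beta\ge\beta_*$ on $[-b,a]$, where $0<\beta_*<1$, then $\pi^2/T^2\ge\frac12(1+\sqrt{\beta_*})$. In particular, $T\le\sqrt2\pi$ always.
\item The function $h$ is continuous on $[0,\infty)^2\times\Lambda$. It tends to $\infty$ as $a+b\to\infty$, and $0<h\le C(a^2+b^2)$ for small $(a,b)\ne0$. These statements are locally uniform in the parameters.
\item On bounded sets, $a\le C(b+\max\{0,-h_b\})$ and $b\le C(a+\max\{0,-h_a\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The functional $\mathcal J$ is strictly convex, coercive, lower semicontinuous, and finite at $z=(a-u)(u+b)$, so it has a unique minimizer. Passing to the concave envelope does not increase $\mathcal J$. The minimizer is therefore concave and positive in the interior, and $T=\int z^{-2/3}du$ is finite. Its Euler-Lagrange equation,
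\begin{equation}\label{E:z}
-z_{uu}=\tfrac32\big(z^{-1/3}+F(u)z^{-5/3}\big),
\end{equation}
is the equation $\cH=0$. Differentiating it gives \eqref{E:ODE} on $(0,T)$, and since $u$ is bounded it extends smoothly to $[0,T]$. Conversely, for any lap, $z$ vanishes to order $3/4$ at the ends. By Hardy's inequality it is a weak solution of \eqref{E:z} in $H_0^1$, and by convexity it is the minimizer.

(ii) Consider the solution with initial data $(-b,0,\sqrt{2F(-b)},j)$, with $j$ near its value on the lap. Its next critical value $a$ is analytic in $(b,j,\mu,\nu)$, because $u''(T)=-\sqrt{2F(a)}\ne0$. Let $\psi=\partial_ju$ and $\phi=u'\psi'-u''\psi$. Then $\zeta=\partial_jz=\frac32\phi/\sqrt{u'}$ satisfies
\[
\zeta_{uu}=\tfrac12\big(z^{-4/3}+5Fz^{-8/3}\big)\zeta .
\]
Since $\phi\sim u''(0)x^3/3$ as $x\to0$, the function $\zeta$ starts from zero and is positive, convex and increasing. Hence $\phi\ge c\sqrt{u'}$ near $T$ for some $c>0$. As $\phi$ is smooth, $\phi(T)>0$, and so $\partial_ja=\psi(T)>0$. Thus $j$ is analytic in $(a,b,\mu,\nu)$, with $\partial_aj>0$. The formulas for $h_a$ and $h_b$ are the first variation of the action at $\cH=0$, and they give $h_{ab}=-\partial_aj$.

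(iii) Let $z_*$ and $u_*$ correspond to the potential $\frac12\beta_*u^2$, with the same endpoints. The right side of \eqref{E:z} decreases in $z$ and increases in $F$, so $z\ge z_*$ and $T\le T_*$. The derivative $u_*'$ is a sum of two sinusoids with frequencies $k_\pm=(1\pm\sqrt{1-\beta_*})^{1/2}$, and $\cH=0$ says that their amplitudes agree. Thus $u_*'$ has a factor $\cos(kx+\mathrm{const})$ with $k=\frac12(k_++k_-)$. It follows that $T_*\le\pi/k$, and $k^2=\frac12(1+\sqrt{\beta_*})$.

(iv) Continuity follows by rescaling $[-b,a]$ to a fixed interval. By \eqref{E:action} and $T\le\sqrt2\pi$, an upper bound on $h$ bounds $\|u\|_{L^4}$ and $\|u''\|_{L^2}$, and hence $a+b$. Near zero, $h$ is positive because $\beta(0)>1$, and a cosine gives the upper bound.

(v) Variation of constants gives
\[
u'(x)=\tfrac{1}{\sqrt2}u''(0)\sin\sqrt2x+\tfrac12u'''(0)(1-\cos\sqrt2x)-\tfrac12\int_0^x\big(1-\cos\sqrt2(x-y)\big)F'(u(y))\,dy .
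\]
Here $u''(0)\le Cb$ and $u'''(0)=-h_b$. Gronwall's inequality for $u+b$ gives the first bound, and the second is symmetric.
\end{proof}

\subsection{The recurrence for the amplitudes}

Suppose that the successive extrema of a function are $(-1)^ia_i$, with \emph{amplitudes} $a_i>0$. Put $h_i(x,y)=h(x,y)$ for even $i$ and $h_i(x,y)=h(y,x)$ for odd $i$, and define
\[
\cW(a)=\sum_ih_i(a_i,a_{i+1}).
\]
Joining the extrema by laps and reflected laps gives a $C^2$ function. By Lemma \ref{L:lap}(ii), it is $C^3$, and hence solves \eqref{E:ODE}, exactly when
\begin{equation}\label{E:rec}
\partial_2h_{i-1}(a_{i-1},a_i)+\partial_1h_i(a_i,a_{i+1})=0 .
\end{equation}
A bounded positive solution of \eqref{E:rec} on $\Z$ gives a solution of \eqref{E:ODE} on all of $\R$, since the zeros of a bounded solution cannot accumulate. Critical points $P=(P_0,P_1)$ of $h$ are the solutions of period two, and they correspond to rolls.

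We use three consequences of Lemma \ref{L:lap}. The first two follow from $h_{ab}<0$, and the third from (iv) and (v).
\begin{enumerate}[(R1)]
\item Suppose that $a$ and $a'$ solve \eqref{E:rec} for $i>k$, and that $a_i\le a_i'$ for $i\ge k$. If equality holds at some $i>k$, then it holds for all $i\ge k$.
\item $\cW(a\wedge a')+\cW(a\vee a')\le\cW(a)+\cW(a')$, where $\wedge$ and $\vee$ are the entrywise minimum and maximum.
\item If a nonnegative sequence has a zero entry next to a positive one, then raising the zero entry slightly lowers $\cW$.
\end{enumerate}

\subsection{Parameterization of the stable manifold}\label{S:param}

Let $\lambda$ be the root of $(1+\lambda^2)^2+\mu=0$ with $\operatorname{Re}\lambda<0<\operatorname{Im}\lambda$. The stable eigenvalues $\lambda,\bar\lambda$ are nonresonant. The local stable manifold of the origin therefore has a real analytic parameterization by $\sigma\in\C$, analytic also in $(\mu,\nu)$, in which the flow is $\sigma'=\lambda\sigma$ and $u=\operatorname{Re}\sigma+O(|\sigma|^2)$ \cite{CFL03}. For $\theta\in\R$, let $u_\theta$ be the solution with $\sigma=e^{\lambda x+\mathrm i\pi\theta}$ for large $x$.

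For large $i-\theta$, the function $u_\theta$ has nondegenerate critical points $x_i=(\pi(i-\theta)+\mathrm{const})/\operatorname{Im}\lambda+o(1)$. The amplitudes $a_i(\theta)=(-1)^iu_\theta(x_i)$ satisfy
\begin{equation}\label{E:tail}
a_i(\theta+2)=a_{i-2}(\theta),\qquad a_i\sim Ce^{-\gamma(i-\theta)},\qquad \partial_\theta a_i\sim\gamma a_i\qquad(i-\theta\to\infty),
\end{equation}
with $C,\gamma>0$, locally uniformly in the parameters. We continue the labeling backward for as long as there are further critical values of alternating sign. Each $a_i$ is then analytic on an open set of $(\theta,\mu,\nu)$. Every positive solution of \eqref{E:rec} that decays at $+\infty$ equals $a(\theta)$ for a unique $\theta$, which we call its \emph{phase}.

\begin{definition}
Let $\Omega_k$ be the set of $(\theta,\mu,\nu)\in\R\times\Lambda$ for which $a_i$ is defined and $a_i>a_{i+2}$ for all $i\ge k$. We call $a(\theta)$ a \emph{monotone front} if it is bounded and $(\theta,\mu,\nu)\in\Omega_k$ for every $k$.
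\end{definition}

By \eqref{E:tail}, $\Omega_k$ is open and contains all sufficiently negative $\theta$. A monotone front converges to a critical point of $h$ as $i\to-\infty$.

\begin{lemma}\label{L:compact}
\begin{enumerate}[(i)]
\item Solutions of \eqref{E:ODE} on $\R$ obey a $C^3$ bound that is uniform on bounded sets of parameters. There are no pulses for $\mu\ge\nu^2/4$.
\item Suppose that a sequence in $\Omega_k$ converges in $\R\times\Lambda$, with $a_k,a_{k+1}$ bounded. Then, at the limit, the $a_i$ with $i\ge k$ are defined and $a_k\ge a_{k+2}$. The limit lies in $\Omega_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Multiply \eqref{E:ODE} by $\chi^8u$, where $\chi$ is a translate of a fixed cutoff. The quartic term absorbs the lower order terms, which gives $\int\chi^8((u'')^2+u^4)\le C$, and the $C^3$ bound follows from the equation. For a pulse, $\int(u''+u)^2+u^2(\mu-\nu u+u^2)=0$, which requires $\mu<\nu^2/4$.

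(ii) Along a subsequence each $a_i$ converges. The limits are positive by monotonicity and \eqref{E:tail}. They solve \eqref{E:rec} and agree with $a(\theta)$ in the tail, so they are the amplitudes of $u_\theta$. Now apply (R1) to this sequence and its shift by two.
\end{proof}

\section{Proving the curves of pulses are unbounded}\label{S:branch}

In this section we fix $\nu\in(\nu_0,\sqrt{9/2}]$, so that $(\mu,\nu)\in\Lambda$ for all $\mu>0$, and we drop $\nu$ from the notation. For $k\in\{0,1\}$, define
\[
Z_k=\{(\theta,\mu)\in\Omega_k:\ u_\theta'''(x_k)=0\}.
\]
Its points are the pulses that are even about $x_k$ and have the shape described in Theorem \ref{T:snake}(ii).

\begin{lemma}\label{L:onset}
For each sufficiently small $\mu>0$ there is exactly one $\theta$ with $(\theta,\mu)\in Z_k$. The corresponding pulse has size $O(\sqrt\mu)$.
\end{lemma}

\begin{proof}
Let $\mu=\varepsilon^2$. The normal form of the reversible $1{:}1$ resonance \cite{IP93,GL95,BK06} provides coordinates $(A,B)\in\C^2$ in which the reverser is $(\bar A,-\bar B)$. After the substitution $(A,B)=e^{\mathrm ix}(\varepsilon\mathsf A,\varepsilon^2\mathsf B)$, $X=\varepsilon x$, we have $u=2\varepsilon\operatorname{Re}(e^{\mathrm ix}\mathsf A)+O(\varepsilon^2)$ and
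\[
\mathsf A_X=\mathsf B+O(\varepsilon),\qquad 4\mathsf B_X=\mathsf A-q|\mathsf A|^2\mathsf A+O(\varepsilon),\qquad q=\tfrac{38}9\nu^2-3>0 .
\]
The remainders vanish at the origin and are small in $C^1$ on bounded sets. For $\varepsilon=0$, the stable manifold is filled by the orbits $\mathsf A=e^{\mathrm i\phi}\sqrt{2/q}\operatorname{sech}(X/2)$. The disc $X\ge-1$ in it meets the fixed plane of the reverser transversally, at the origin and at the two points $X=0$, $\phi\in\{0,\pi\}$.

The time-$2\pi\lfloor1/\varepsilon\rfloor$ maps converge in $C^1$ as $\varepsilon\to0$. The true stable manifold therefore contains a $C^1$-close compact disc $\mathcal D$, which has exactly two nonzero symmetric points, one with each sign of $u$. Along any orbit, the amplitudes just after it enters $\mathcal D$ are smaller than those near $X=0$. A half orbit with decreasing amplitudes must thus lie in $\mathcal D$. This proves uniqueness and the size estimate.

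For existence, note that the same observation bounds $\{\theta:(\theta,\mu)\in\Omega_{k-1}\}$ from above, because only boundedly many extrema in $\mathcal D$ can precede the tail \eqref{E:tail}. Let $\theta$ be the smallest number not in this set. By Lemma \ref{L:compact}(ii), $(\theta,\mu)\in\Omega_k$ and $a_{k-1}=a_{k+1}$. The two laps that meet at $x_k$ are mirror images, so $u_\theta'''(x_k)=0$.
\end{proof}

\begin{proposition}\label{P:curve}
The set $Z_k$ contains a continuous curve $(\theta(\ell),\mu(\ell))$, $0<\ell<\infty$, with $\mu(\ell)\to0$ as $\ell\to0$. As $\ell\to\infty$, we have $\theta(\ell)\to\infty$ and $\liminf\mu(\ell)>0$.
\end{proposition}

\begin{proof}
First, $Z_k$ is closed in the half plane $\mu>0$. Indeed, by Lemma \ref{L:compact}, a limit point is an even pulse with $a_i\ge a_{i+2}$ for $i\ge k-1$, and (R1) makes these inequalities strict for $i\ge k$. Next, $\theta$ is bounded below on $Z_k$ when $\mu$ lies in a compact subset of $(0,\infty)$. This is because $\lambda^2\notin\R$, so $u'$ and $u'''$ do not vanish together in the tail.

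Near each of its points, $Z_k$ is the zero set of an analytic function. Its interior is thus both open and closed, and so it is empty. By Puiseux's theorem, near any non-isolated point $Z_k$ is a finite union of analytically parameterized arcs that pass through that point. Joining these arcs, we obtain a one-dimensional manifold without boundary that maps properly into the half plane. This map is onto the non-isolated points of $Z_k$, and it is injective outside a discrete set.

By Lemma \ref{L:onset}, the part of $Z_k$ with small $\mu$ is the graph of a continuous function of $\mu$. The component of the manifold that contains this graph is a line. Its other end stays away from $\mu=0$, stays in $\mu<\nu^2/4$, and leaves every compact set. Hence $\theta\to+\infty$ along it.
\end{proof}

Let $\varphi_\ell$ be the pulse $u_{\theta(\ell)}$, centered at $x_k$. By \eqref{E:tail} and monotonicity, its amplitudes $a_i$ with $k\le i\le\theta(\ell)$ are bounded below by a positive constant for large $\ell$. Together with the $C^3$ bound, this gives $\|\varphi_\ell\|_{L^2}\to\infty$. Parts (i) and (ii) of Theorem \ref{T:snake} are proved.

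\section{Uniqueness and nondegeneracy of the Maxwell roll}\label{S:roll}

We now study rolls with $\cH=0$ and zero energy. Rescale the period to $2\pi$, let $p$ be the square of the wavenumber, and write $\av\cdot$ for the mean. For even $2\pi$-periodic $u\in H^2$, the mean energy is
\[
E(u,p)=\big\langle\tfrac12(pu''+u)^2+F(u)-\tfrac12u^2\big\rangle .
\]
We also set $r=\frac13\nu^2-\mu=\frac19\nu^2+1-\beta_0$, so that $F''(u)=3(u-\frac13\nu)^2+1-r$.

\begin{definition}
Let $\cG$ be the set of $(u,p,\mu,\nu)$ such that $E=0$, $D_{(u,p)}E=0$, $\av{u\cos x}>0$, and
\[
\nu>0,\qquad\beta_0>0,\qquad r<\tfrac{29}{12},\qquad p\ge\tfrac34 .
\]
\end{definition}

A critical point $P$ of $h$ with $h(P)=0$ gives a roll that satisfies the first three conditions, when its maximum is placed at $x=0$. Here $\partial_pE=0$ follows from $E=0$ and $\av{\cH}=0$. We will show that elements of $\cG$ are close to a cosine, and then that $D^2E$ is positive definite on $\cG$. All decimal constants below have been rounded in the safe direction.

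\subsection{Analytic framework}

In this section, $(f,f')=2\av{ff'}$, $\|f\|^2=(f,f)$, and $f_n=(f,\cos nx)$ for $n\ge1$. The projection onto the harmonics $n\ge3$ is $\pi_3$, and $O_1(x)$ denotes a quantity of modulus at most $x$. For an element of $\cG$, write $u=c+AW$ with $\av W=0$ and $W_1=1$, and put
\[
\alpha=A^2,\qquad g=\tfrac13\nu-c,\qquad\epsilon=gA,\qquad d=1-p,\qquad w_k=\av{W^k}.
\]
The conditions $D_uE=0$ and $\partial_pE=0$ give
\begin{gather}
\big((n^2p-1)^2-r\big)W_n+\big(\alpha W^3-3\epsilon W^2+3g^2W\big)_n=0,\qquad n\ge1,\label{E:modes}\\
\sum_{n\ge2}n^2(n^2p-1)W_n^2=d .\label{E:period}
\end{gather}
The case $n=1$ of \eqref{E:modes} reads
\begin{equation}\label{E:first}
F''(c)=1-r+3g^2=1-d^2+3\epsilon(W^2)_1-\alpha(W^3)_1 .
\end{equation}
Testing $D_uE=0$ with $1$ and with $u$, and using $E=0$, we find
\begin{equation}\label{E:virial}
\av{F'(u)}=0,\qquad\av{uF'(u)-2F(u)}=0 .
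\end{equation}
Expanded about $c$, these say that $F'(c)=3g\alpha w_2-A^3w_3$ and $F(c)=\frac14\alpha^2w_4-\frac12\epsilon\alpha w_3$. The inequality $F(c-\lambda A)\ge0$, where now $\lambda$ is any real number, therefore becomes
\begin{equation}\label{E:pos}
\epsilon\big(3\lambda w_2-\lambda^3+\tfrac12w_3\big)\le\tfrac12\lambda^2F''(c)+\alpha\big(\tfrac14w_4+\lambda w_3+\tfrac14\lambda^4\big).
\end{equation}
The substitution $(W(x),g)\mapsto(-W(x+\pi),-g)$ preserves \eqref{E:modes}--\eqref{E:first} and the family \eqref{E:pos}, and it takes the Hessian of $E$ to an equivalent form. In Lemmas \ref{L:box}--\ref{L:Hessian} we may thus assume that $s:=W_2\ge0$.

Write $W=W^\circ+\eta$, where $W^\circ=\cos x+s\cos2x$. Define $y$, $\tau\ge0$ and $z\ge0$ by
\[
y=\eta_3,\qquad16(16p-1)\tau^2=\sum_{n\ge4}n^2(n^2p-1)\eta_n^2,\qquad z^2=y^2+\tau^2 .
\]
Then $\sum_{n\ge4}\eta_n^2\le\tau^2$, and \eqref{E:period} becomes
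\begin{equation}\label{E:ellipsoid}
4(4p-1)s^2+9(9p-1)y^2+16(16p-1)\tau^2=d .
\end{equation}
With $Y=3W^\circ+\eta$, direct expansion gives
\begin{equation}\label{E:expand}
\begin{aligned}
\pi_3(W^\circ)^2&=s\cos3x+\tfrac12s^2\cos4x,\\
\pi_3(W^\circ)^3&=\tfrac14(1+3s^2)\cos3x+\tfrac34s\cos4x+\tfrac34s^2\cos5x+\tfrac14s^3\cos6x,\\
(W^2)_1&=s(1+y)+(\cos x,\eta^2),\\
(W^2)_2&=\tfrac12+y+s\eta_4+(\cos2x,\eta^2),\\
(W^3)_1&=\tfrac34+\tfrac32s^2+\tfrac34(1+s^2)y+\tfrac32s\eta_4+\tfrac34s^2\eta_5+(Y\cos x,\eta^2),\\
(W^3)_2&=\tfrac32s+\tfrac34s^3+\tfrac32sy+\tfrac34\eta_4+\tfrac32s\eta_5+\tfrac34s^2\eta_6+(Y\cos2x,\eta^2),\\
w_3&=\tfrac34s(1+2y+s\eta_4)+\tfrac12(Y,\eta^2),\\
w_4&=\tfrac38+\tfrac32s^2+\tfrac38s^4+2((W^\circ)^3,\eta)+O_1\big(3(1+s+\|\eta\|_\infty)^2z^2\big).
\end{aligned}
\end{equation}
Let $K_k=(W^k)_2-s(W^k)_1$. Eliminating $r$ between the cases $n=1,2$ of \eqref{E:modes}, we obtain
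\begin{equation}\label{E:second}
(15p^2-6p)s=3\epsilon K_2-\alpha K_3 .
\end{equation}
The cubic in \eqref{E:modes} is an increasing function of $W$. Testing \eqref{E:modes} with $\eta$ therefore yields
\begin{equation}\label{E:high}
\big((9p-1)^2-r\big)y^2+\big((16p-1)^2-r\big)\tau^2\le3\epsilon((W^\circ)^2,\eta)-\alpha((W^\circ)^3,\eta).
\end{equation}

\subsection{Bounds on the Fourier coefficients}

\begin{lemma}\label{L:box}
On $\cG$ we have
\begin{gather*}
\alpha\le3.5,\quad d\le0.055,\quad s\le0.062,\quad|y|\le0.023,\quad\tau\le0.009,\quad z\le0.025,\\
s+\|\eta\|_\infty\le0.08,\qquad-0.61\alpha z\le\epsilon\le0.268+0.034\alpha .
\end{gather*}
Moreover, for some $\vartheta\in[0,0.77]$,
\begin{equation}\label{E:second2}
(15p^2-6p+\vartheta\alpha)s=3\epsilon\big(\tfrac12-s^2+O_1(1.03z)\big)+O_1(0.85\alpha z).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: crude bounds.} Since $p\ge3/4$, equation \eqref{E:period} and the Cauchy-Schwarz inequality give
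\[
s\le0.177,\qquad z\le0.0696,\qquad\tau\le0.0377,\qquad s+\|\eta\|_\infty\le0.2 .
\]
Then $Y\cos x\ge-0.03$, and so $(W^3)_1\ge0.697+1.41s^2-0.057s$. Also $|(W^2)_1|\le1.07s+0.005$. Minimizing over $g$ in \eqref{E:first} gives $r\ge\alpha[(W^3)_1-\frac34(W^2)_1^2]\ge0.695\alpha$. Hence $\alpha\le3.5$.

\emph{Step 2: an upper bound for $\epsilon$.} Take $\lambda=3/5$ in \eqref{E:pos} and use \eqref{E:first}. The result is $\epsilon D\le0.18+\alpha U$, where
\begin{align*}
D&=0.684-0.165s+0.9s^2+0.21sy+0.375s^2\eta_4+(0.9+\tfrac14Y-0.54\cos x,\eta^2),\\
U&=\big\langle0.0324+\tfrac14W^4+(0.6-0.36\cos x)W^3\big\rangle .
\end{align*}
We have $D\ge0.684-0.18s+0.88s^2\ge0.674$. For $|W-\cos x|\le0.2$, the second $W$-derivative of the integrand of $U$ is at most $6.048$. By Taylor's formula,
\begin{align*}
U&\le-0.00885+0.45s+0.105s^2+\tfrac3{32}s^4+(-0.01+0.9s+0.24s^2)y\\
&\qquad+(0.105s+0.45s^2)\eta_4+0.24s^2\eta_5+\tfrac18s^3\eta_6+1.512z^2\\
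&\le-0.008+0.45s(1+2y+\tfrac13s)+1.7z^2,
\end{align*}
where we used $0.01|y|\le0.00014+0.18y^2$. Therefore
\begin{equation}\label{E:eps}
\epsilon\le0.2671-0.0118\alpha+0.668\alpha s(1+2y+\tfrac13s)+2.53\alpha z^2 .
\end{equation}

\emph{Step 3: a quadratic inequality.} Add $s$ times \eqref{E:second} to \eqref{E:high}. By \eqref{E:expand}, the right side of the sum is $\frac32s\epsilon k-\alpha R$, where, with $\chi=\cos2x-s\cos x$,
\begin{align*}
k&=1-2s^2+(4-2s^2)y+3s\eta_4+2(\chi,\eta^2),\\
R&=\tfrac34s^2(1-s^2)+(\tfrac14+\tfrac32s^2-\tfrac34s^4)y+\tfrac32s(1-s^2)\eta_4+(\tfrac94s^2-\tfrac34s^4)\eta_5+s^3\eta_6+s(Y\chi,\eta^2).
\end{align*}
Put $m=2.4z^2+6.3\tau^2$. Using Step 1 and $3s\tau\le0.36s^2+6.25\tau^2$, we find
\begin{gather*}
0<k\le\bar k:=1+4y-1.5s^2+m\le1.3,\\
(1+2y+\tfrac13s)\bar k\le1.022+(6+\tfrac43s)y+8y^2+1.2m,\\
R\ge0.726s^2+(\tfrac14+\tfrac32s^2-\tfrac34s^4)y-1.51s\tau-4.25sz^2 .
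\end{gather*}
Now insert \eqref{E:eps}. The terms linear in $y$ have a total coefficient between $-\alpha/4$ and $0.29$, and we obtain
\[
\tfrac32s\epsilon k-\alpha R\le(0.401-0.0177\alpha)s+0.3\alpha s^2+\max\{\tfrac14\alpha,0.29\}|y|+7.08y^2+7.5\tau^2+5.29s\tau .
\]
We have $5.29s\tau\le0.1s^2+70\tau^2$ and $r<2.42$. The last bound is convex in $\alpha$, so we may replace $\alpha$ by one of $0$ and $3.5$. Thus
\begin{equation}\label{E:quad}
(15p^2-6p-b_1)s^2+\big((9p-1)^2-9.5\big)y^2+\big((16p-1)^2-80\big)\tau^2\le b_2s+b_3|y|
\end{equation}
holds with $(b_1,b_2,b_3)=(0.1,\,0.401,\,0.29)$ or with $(b_1,b_2,b_3)=(1.15,\,0.34,\,0.875)$.

\emph{Step 4: conclusion.} Subtract $\frac34(p-\frac12)$ times \eqref{E:ellipsoid} from \eqref{E:quad}. The coefficient of $\tau^2$ stays positive, and completing the squares in $s$ and $|y|$ gives
\[
\tfrac34(p-\tfrac12)(1-p)\le\frac{b_2^2}{4(3p^2+3p-1.5-b_1)}+\frac{b_3^2}{4\big((9p-1)(2.25p+2.375)-9.5\big)} .
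\]
On $[0.75,0.945]$ the left side is concave and the right side is convex. At $p=0.75$, the left side exceeds $0.046$ and the right side is below $0.037$. At $p=0.945$, the left side exceeds $0.0183$ and the right side is below $0.0180$. Hence $p>0.945$.

The three coefficients on the left of \eqref{E:quad} are now at least $7.725-b_1$, $46.8$ and $119$. Completing squares gives the bounds on $s$, $y$ and $\tau$, and \eqref{E:period} gives the bound on $s+\|\eta\|_\infty$. Equation \eqref{E:second2} is \eqref{E:second}, expanded with \eqref{E:expand}, where $\vartheta=\frac34(1-s^2)(1+y)$. The bounds on $\epsilon$ follow from \eqref{E:eps}, and from \eqref{E:second2} with $s\ge0$.
\end{proof}

The Hessian degenerates as $\alpha\to0$, so at small amplitude we need a bound that is sharp to leading order.

\begin{lemma}\label{L:small}
If $\alpha\le1$, then $\epsilon^2\le\frac3{38}\alpha$, $s\le0.06A$, $z\le0.006\alpha$ and $d\le0.046\alpha$.
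\end{lemma}

\begin{proof}
Here $|\epsilon|\le0.302$. The right side of \eqref{E:high} is at most $(0.26\alpha+3.01|\epsilon|s)z$, and the left side is at least $53.9z^2$. With \eqref{E:ellipsoid} and \eqref{E:second2}, this gives
\begin{equation}\label{E:scaled}
z\le\bar z:=0.0049\alpha+0.056|\epsilon|s\le0.006,\qquad d\le12s^2+68\bar z^2,\qquad s\le0.205|\epsilon|+0.0007\alpha .
\end{equation}
It therefore suffices to prove the bound on $\epsilon$.

Suppose that $\alpha<\frac{38}3\epsilon^2$. Then $\epsilon>0$ by Lemma \ref{L:box}, and \eqref{E:scaled} gives $s\le0.21\epsilon$ and $z\le0.074\epsilon^2$. By \eqref{E:second2}, $s\ge\frac16\epsilon(1-0.1\alpha-0.25\epsilon^2)$. From \eqref{E:first} and \eqref{E:expand} we obtain
\[
F''(c)\le1+0.66\epsilon^2-0.74\alpha,\qquad\tfrac18\epsilon(1-0.1\alpha-0.5\epsilon^2)\le w_3\le0.16\epsilon,\qquad\tfrac14w_4\le\tfrac3{32}+0.03\epsilon^2 .
\]
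Insert these bounds and $w_2\ge\frac12$ into \eqref{E:pos}, with $\lambda=\frac32\epsilon$. We find
\[
\epsilon^2\big(\tfrac{19}{16}+0.4\alpha-4.2\epsilon^2\big)\le\tfrac3{32}\alpha .
\]
This inequality is affine in $\alpha$, and it fails both at $\alpha=0$ and at $\alpha=\frac{38}3\epsilon^2$, which is a contradiction.
\end{proof}

\subsection{Positivity of the Hessian}

\begin{lemma}\label{L:Hessian}
The Hessian of $E$ with respect to $(u,p)$ is positive definite at every point of $\cG$.
\end{lemma}

\begin{proof}
Let $V=F''(u)-1\ge-r$ and $\Sigma=\sum_{n\ge1}n^4W_n^2$. For a variation $(\psi,\varpi)$ of $(u,p)$, with $\psi_0=\av\psi$, twice the Hessian is
\[
2\psi_0^2+\sum_{n\ge1}(n^2p-1)^2\psi_n^2+(V,\psi^2)+4A\varpi\sum_{n\ge1}n^2(n^2p-1)W_n\psi_n+\alpha\Sigma\varpi^2 .
\]
Put $Q=\sum_{n\ge2}(n^2p-1)^2\psi_n^2$. By \eqref{E:period}, $(\Sigma-1)/\Sigma\le\frac43d$. Minimizing over $\varpi$ therefore costs at most
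\[
\frac4\Sigma\Big(d|\psi_1|+\sqrt{(\Sigma-1)Q}\Big)^2\le36d^2\psi_1^2+6dQ .
\]
Write $\psi=\psi^\circ+\pi_3\psi$, and let $V_0=\av V$ and $\varrho=\|\pi_3V\|$. Since $(1-6d)(9p-1)^2-r\ge35$, minimizing over $\pi_3\psi$ costs at most $\frac1{35}\|\pi_3(V\psi^\circ)\|^2$, and
\[
\|\pi_3(V\psi^\circ)\|\le\varrho|\psi_0|+\big(\tfrac12|V_2|+\varrho\big)|\psi_1|+\Big(\tfrac12\sqrt{V_1^2+V_2^2}+\varrho\Big)|\psi_2| .
\]
Next,
\[
(V,(\psi^\circ)^2)=V_0(2\psi_0^2+\psi_1^2+\psi_2^2)+V_1\psi_1(2\psi_0+\psi_2)+V_2(2\psi_0\psi_2+\tfrac12\psi_1^2)+V_3\psi_1\psi_2+\tfrac12V_4\psi_2^2 .
\]
With $\omega=\min\{A,1\}$, the sum of the last two terms has modulus at most $\frac12\omega\varrho\psi_1^2+\frac58\omega^{-1}\varrho\psi_2^2$. What remains of the Hessian is thus bounded below by
\[
M_0\psi_0^2+M_1\psi_1^2+M_2\psi_2^2+V_1\psi_1(2\psi_0+\psi_2)+2V_2\psi_0\psi_2,
\]
where
\begin{align*}
M_0&=2+2V_0-\tfrac3{35}\varrho^2,\\
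M_1&=V_0+\tfrac12V_2-35d^2-\tfrac12\omega\varrho-\tfrac3{35}\big(\tfrac12|V_2|+\varrho\big)^2,\\
M_2&=(1-6d)(3-4d)^2+V_0-\tfrac58\omega^{-1}\varrho-\tfrac3{35}\Big(\tfrac12\sqrt{V_1^2+V_2^2}+\varrho\Big)^2 .
\end{align*}
After minimizing over $\psi_1$, it suffices to show that $M_1>0$ and that, for some $\kappa\ge V_1^2/M_1$,
\begin{equation}\label{E:block}
\begin{pmatrix}M_0-\kappa&V_2-\frac12\kappa\\V_2-\frac12\kappa&M_2-\frac14\kappa\end{pmatrix}>0 .
\end{equation}

By \eqref{E:first}, we have
\begin{gather*}
V_0=\alpha\big(3w_2-(W^3)_1\big)+3\epsilon(W^2)_1-d^2,\qquad V_n=3\alpha(W^2)_n-6\epsilon W_n\quad(n\ge1),\\
\varrho\le3\alpha\Big(\sqrt{s^2+y^2}+2\tau+0.08\sqrt{s^2+z^2}\Big)+6|\epsilon|z .
\end{gather*}
Substituting \eqref{E:expand} and Lemmas \ref{L:box} and \ref{L:small} gives the bounds in Table \ref{T:bounds}. For $V_1$ in the right column, use \eqref{E:eps}, which gives $-V_1\le1.603+\alpha(1.35s-0.059)\le1.7$.

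\begin{table}[H]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|r|l|l|}
\hline
&$0<\alpha\le1$&$1\le\alpha\le3.5$\\\hline
$V_0\ge$&$0.74\alpha$&$0.72\alpha$\\
$V_1^2\le$&$\frac{54}{19}\alpha(1+0.001\alpha)$&$2.9$\\
$V_2\in$&$[1.37\alpha,\ 1.53\alpha]$&$[1.41\alpha-0.1,\ 1.58\alpha]$\\
$V_0+\frac12V_2\ge$&$1.5\alpha-0.02\alpha^2$&$1.425\alpha-0.05$\\
$\varrho\le$&$0.25\alpha^{3/2}$&$0.28\alpha+0.04$\\
$d\le$&$0.046\alpha$&$0.055$\\\hline
\end{tabular}
\caption{Bounds used in the estimate of the Hessian.}\label{T:bounds}
\end{table}

Suppose first that $\alpha\le1$. The table gives $M_0\ge2+1.47\alpha$, $M_1\ge1.5\alpha-0.31\alpha^2$ and $M_2\ge9-3.2\alpha$. We may take $\kappa=\frac{36}{19}+\frac12\alpha$. With $v=V_2/\alpha\in[1.37,1.53]$, the matrix in \eqref{E:block} is bounded below by
\[
\frac2{19}\begin{pmatrix}1&-9\\-9&81\end{pmatrix}+\alpha\begin{pmatrix}0.97&v-\frac14\\v-\frac14&-3.33\end{pmatrix}.
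\]
For fixed $v$, this is positive semidefinite at $\alpha=0$ and positive definite at $\alpha=1$. Hence it is positive definite for $0<\alpha\le1$.

Now suppose that $1\le\alpha\le3.5$. The lower bounds for $(M_0,M_1,M_2)$ given by the table are concave in $\alpha$. They are at least $(3.43,\,1,\,5.5)$ at $\alpha=1$ and at least $(6.95,\,3,\,5.74)$ at $\alpha=3.5$. We may thus take $\kappa=2.9$. By concavity, it suffices to check \eqref{E:block} at these two values of $\alpha$. At $\alpha=1$, the diagonal entries are at least $0.53$ and $4.77$, and the off-diagonal entry has modulus at most $0.14$. At $\alpha=3.5$, the corresponding numbers are $4.05$, $5.01$ and $4.08$. In both cases the matrix is positive definite.
\end{proof}

\subsection{The Maxwell curve}

\begin{proposition}\label{P:unique}
For each $\nu$ there is at most one element of $\cG$, and it depends analytically on $\nu$.
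\end{proposition}

\begin{proof}
By Lemma \ref{L:box}, all the inequalities that define $\cG$ are strict on $\cG$. The Hessian is Fredholm of index zero, so it is invertible by Lemma \ref{L:Hessian}, and $\partial_\mu E=\frac12\av{u^2}>0$. By the implicit function theorem, each component of $\cG$ is an analytic graph over an open interval of $\nu$, along which $\mu'=\frac23\av{u^3}/\av{u^2}$.

By \eqref{E:virial}, $\av{u^4}=\frac23\nu\av{u^3}$. H\"older's inequality then gives $0<\mu'\le\frac49\nu$ and $\av{u^4}\le(\frac23\nu)^4$. As $\nu$ decreases, $r$ decreases and $\beta_0$ does not. Also $\beta_0\le1$, because $E=0$. By compactness, a component can therefore end on the left only if $\alpha\to0$. In that limit $F(c)\to0$, so $c\to0$. Lemma \ref{L:small} and \eqref{E:first} then give $p\to1$ and $\mu\to0$.

Near $(u,p,\mu)=(0,1,0)$, a Lyapunov-Schmidt reduction eliminates every Fourier coefficient except $A$. To leading order,
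\begin{equation}\label{E:weak}
u=A\cos x+\nu A^2\big(\tfrac12+\tfrac1{18}\cos2x\big).
\end{equation}
The reduced energy is $\alpha\Phi$, where $\Phi$ is analytic and
\[
\Phi=\tfrac14\big(\mu+(1-p)^2\big)+\alpha\big(\tfrac3{32}-\tfrac{19}{144}\nu^2+O(|\mu|+|1-p|+\alpha)\big).
\]
Elements of $\cG$ satisfy $\Phi=\Phi_p=\Phi_\alpha=0$. At $\alpha=0$, these equations force $(\mu,p,\nu)=(0,1,\nu_0)$, and their Jacobian in $(\mu,p,\nu)$ is invertible there. The small solutions thus form a single arc, parameterized by $\alpha$. Every component of $\cG$ contains an initial piece of this arc, so there is at most one component.
\end{proof}

\begin{proposition}\label{P:Maxwell}
For $\nu_0<\nu\le\sqrt{15}$, let
\[
\mu_M(\nu)=\sup\{\mu:\ (\mu,\nu)\in\Lambda,\ \inf h<0\}.
\]
At $\mu=\mu_M(\nu)$ we have $\mu>0$, $\beta_0>\frac14$ and $h\ge0$. Apart from the origin, $h$ has exactly one zero $P$. It lies in $(0,\infty)^2$, its roll belongs to $\cG$, and $D^2h(P)>0$. Both $\mu_M$ and $P$ are analytic in $\nu$.
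\end{proposition}

\begin{proof}
If $\nu^2\le27/8$, then $\beta_0>\frac14$ for all $\mu>0$, and the test function \eqref{E:weak} shows that $\inf h<0$ for small $\mu$. If $27/8<\nu^2\le15$, choose $\mu>0$ so that $\beta_0=\frac14$, and let $n=\nu/3$. The function $u=n+\sqrt{4r/3}\cos x$ changes sign and has
\[
E(u,1)=\tfrac1{12}n^4-\tfrac18n^2-\tfrac3{32}<0 .
\]
By \eqref{E:action}, $h\ge0$ when $\beta_0\ge1$. So $\mu_M$ is finite and positive, and $\beta_0>\frac14$ there.

By Lemma \ref{L:lap}(iv), at $\mu_M$ the function $h$ is nonnegative and has a zero $P\ne0$. By (v), both entries of any such zero are positive. Its roll has $p\ge\frac34$ by (iii), and $r<\frac19\nu^2+\frac34\le\frac{29}{12}$, so it belongs to $\cG$. Proposition \ref{P:unique} gives uniqueness and analyticity.

Finally, $h(a,b)=T\,E(u,\pi^2/T^2)$, where $u$ is the rescaled even extension of the lap. The map $(a,b)\mapsto u$ has injective derivative, and $E$ and $DE$ vanish at $P$. Hence $D^2h(P)>0$ by Lemma \ref{L:Hessian}.
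\end{proof}

\begin{remark}\label{R:saddle}
Near $P$, the recurrence \eqref{E:rec} defines an analytic map $\Theta:(a_0,a_1)\mapsto(a_{-2},a_{-1})$. The eigenvalues $\xi$ of $D\Theta(P)$ satisfy $2+\xi+\xi^{-1}=4h_{aa}h_{bb}/h_{ab}^2>4$, and its eigenvectors have entries of equal sign. So $P$ is a saddle with positive eigenvalues. Its local stable curve $\Gamma$ is analytic and depends analytically on $\nu$. On the half of $\Gamma$ below $P$, the map $\Theta$ increases both coordinates.
\end{remark}

\section{Proving the invariant manifolds do not coincide}\label{S:split}

\begin{definition}
We call $(\mu,\nu)\in\Lambda$ \emph{unpinned} if $a(\theta)$ is a monotone front for every $\theta\in\R$. We let $\cN$ be the set of $\nu\in(\nu_0,\sqrt{15}]$ for which $(\mu_M(\nu),\nu)$ is unpinned.
\end{definition}

\subsection{Unpinned parameters lie on the Maxwell curve}

\begin{lemma}\label{L:Birkhoff}
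At an unpinned parameter, all the fronts $a(\theta)$ have the same limit $P=(P_0,P_1)$ at $-\infty$. Moreover, $h(P)=0$, and $h(a,0)\ge0$ for $0\le a\le P_0$.
\end{lemma}

\begin{proof}
Define
\[
j_i=\partial_1h_i(a_i,a_{i+1})=(-1)^iu_\theta'''(x_i),\qquad S_i=\sum_{l\ge i}h_l(a_l,a_{l+1}).
\]
By \eqref{E:rec}, $dS_i=j_i\,da_i$ and $-j_i=\partial_1h_i(a_i,a_{i-1})$. Since $a_{i-1}>a_{i+1}$, it follows that $j_i>0$. The curve $\theta\mapsto(a_i,j_i)$ starts from the origin at $\theta=-\infty$, and it is bounded by Lemma \ref{L:compact}. It is simple, because $(a_i,j_i)$ determines the solution.

Call $\theta$ a record of $a_i$ if $a_i(\theta')\le a_i(\theta)$ for all $\theta'<\theta$, and let $R_i$ be the closed set of records. Since $a_i(\theta+2)>a_i(\theta)$, there are arbitrarily large strict records. At a strict record, close the curve by a vertical segment and a piece of the horizontal axis. Then $S_i(\theta)$ is the enclosed area, so
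\begin{equation}\label{E:area}
0\le S_i(\theta)\le C .
\end{equation}

We claim that if $\theta\in R_i$, then $a_l(\theta')<a_l(\theta)$ for all $l>i$ and $\theta'<\theta$. By \eqref{E:tail}, this holds when $l$ is large or $\theta'$ is very negative. At the smallest $\theta'$ for which it failed, we would contradict (R1). In particular, $R_i\subset R_{i+1}$.

Let $(\theta_1,\theta_2)$ be a gap of $R_i$, that is, a component of its complement. It is bounded, and $a_i(\theta_1)=a_i(\theta_2)$. By the claim, $j_i(\theta_2)<j_i(\theta_1)$. The corresponding arc lies to the left of the vertical segment joining its ends. Together they enclose a region of area $L=S_i(\theta_1)-S_i(\theta_2)>0$, which we call the area of the gap. Between any two records, the increment of $S_i$ is $\int_{R_i}j_i\,da_i$ minus the areas of the intervening gaps. The integral is at most $\sup j_i\cdot\sup a_i$. By \eqref{E:area}, the total area of all gaps is therefore finite.

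Now consider a gap $I$ of $R_{i-1}$, of area $L'$, at whose ends $a_{i-1}=\bar a$. Since $S_{i-1}=h_{i-1}+S_i$ and $j_i=-\partial_2h_{i-1}(a_{i-1},a_i)$, we have
\[
-L'=\int_{R_i\cap I}\big[\partial_2h_{i-1}(\bar a,a_i)-\partial_2h_{i-1}(a_{i-1},a_i)\big]\,da_i-\sum L,
\]
where the sum is over the gaps of $R_i$ in $I$. The bracket is nonpositive, because $a_{i-1}\le\bar a$ on $I$. Hence each gap of $R_i$ lies in a gap of $R_{i-1}$ of at least the same area.

Suppose that $R_0$ had a gap $I_0$ of area $L$. By the shift relation in \eqref{E:tail}, for each $m\ge0$ it would have a gap of area at least $L$ containing $I_0+2m$. Since gaps are bounded, the total area would be infinite. So there are no gaps, and every $a_i$ is strictly increasing in $\theta$.

All the fronts therefore have the same limit $P$. Since $S_0(\theta+2)-S_0(\theta)\to2h(P)$ as $\theta\to\infty$, the bound \eqref{E:area} gives $h(P)=0$. Finally, each $a\in(0,P_0)$ equals $a_0(\theta)$ for some $\theta$, and $h_a(a,b)\ge j_0>0$ for $0<b\le a_1(\theta)$. Letting $b\to0$, we see that $h(\cdot,0)$ is nondecreasing on $[0,P_0]$.
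\end{proof}

\begin{proposition}\label{P:onlyMaxwell}
If $\nu_0<\nu\le\sqrt{9/2}$ and $(\mu,\nu)$ is unpinned, then $\mu=\mu_M(\nu)$.
\end{proposition}

\begin{proof}
We first show that $\beta>\frac14$ on $[-P_1,P_0]$. If not, then $\beta(a)\le\frac14$ for some $0<a\le\min\{P_0,\frac23\nu\}$. Let $u=a\sin^3(x/\sqrt5)$ on $[0,\sqrt5\pi/2]$. Its two frequencies $k$ both satisfy $(1-k^2)^2=\frac{16}{25}$, so its action is $\frac12\int(\beta(u)-\frac9{25})u^2$. We have
\[
\beta(u)-\beta(a)=(a-u)(\tfrac23\nu-a)+\tfrac12(a-u)^2 .
\]
The integrals of $\sin^6$, $\sin^9$ and $\sin^{12}$ over $[0,\pi/2]$ are $\frac{5\pi}{32}$, $\frac{128}{315}$ and $\frac{231\pi}{2048}$. The mean of $\beta(u)-\beta(a)$ with weight $u^2$ is therefore at most
\[
0.173\,a(\sqrt2-a)+0.0335\,a^2<0.11=\tfrac9{25}-\tfrac14 .
\]
This gives $h(a,0)<0$, contrary to Lemma \ref{L:Birkhoff}.

By Lemma \ref{L:lap}(iii), the roll of $P$ has $p\ge\frac34$. Since $r<\frac32$, it belongs to $\cG$. The result follows from Propositions \ref{P:unique} and \ref{P:Maxwell}.
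\end{proof}

\subsection{Splitting at $\nu=\sqrt{15}$}

\begin{proposition}\label{P:anchor}
We have $\sqrt{15}\notin\cN$.
\end{proposition}

\begin{proof}
Let $\nu=\sqrt{15}$, $\mu=\mu_M(\nu)$ and $n=\nu/3$, so that $n^2=\frac53$ and $r=\frac83-\beta_0$. We begin by locating the Maxwell roll $u$, in the notation of \S\ref{S:roll}. Lemmas \ref{L:box} and \ref{L:small} give $|g|\le0.302$. Expanding \eqref{E:virial} about $n$, we find
\begin{equation}\label{E:quartic}
\av{(u-n)^4}=n^4+2\beta_0n(n-g).
\end{equation}
Write $u-n=o+e$, where $o$ and $e$ contain the odd and the even harmonics. Testing \eqref{E:modes} with $o$ gives $\av{o^4}+3\av{o^2e^2}\le r\av{o^2}$. By Lemma \ref{L:box},
\[
\av{o^4}\ge\av{o^2}^2+\tfrac12(o^2)_2^2\ge1.452\av{o^2}^2,\qquad\av{e^4}\le\|e\|_\infty^2\av{e^2}\le0.021 .
\]
Hence
\[
\av{(u-n)^4}\le2r\av{o^2}-\av{o^4}+\av{e^4}\le r^2/1.452+0.021 .
\]
If $\beta_0\ge0.36$, this is less than $3.69$, whereas \eqref{E:quartic} exceeds $3.69$. So $0.25<\beta_0<0.36$ and $r>2.306$. By \eqref{E:first}, $r\le0.29+0.78\alpha$, so $A\ge1.6$ and
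\[
P_0\ge n-0.302+0.92A>2.4 .
\]

We can now write $F'(u)=u(u-u_1)(u-u_2)$, where $u_{1,2}=\frac12(3n\mp\sqrt{n^2-4\beta_0})$ satisfy $0<u_1<1.7<u_2<2.35$. Suppose that the parameter is unpinned. Since $u_2<P_0$, some front $u$ has a maximum equal to $u_2$, say at $x=0$. There $u'''>0$, by the proof of Lemma \ref{L:Birkhoff}, and
\[
-u''(0)=\sqrt{2F(u_2)}=u_2\sqrt{u_2(2u_1-u_2)/6}\le u_1u_2/\sqrt6\le0.7u_2 .
\]
On the lap that follows, $v=u_2-u\ge0$ satisfies
\[
v''''+2v''=u(u_1-u)v\le Mv,\qquad M=\tfrac{185}{256}>\tfrac14u_1^2 .
\]
The fundamental solution of $\partial_x^4+2\partial_x^2-M$ is
\[
G(x)=\frac8{21}\Big(\frac{\sinh k_1x}{k_1}-\frac{\sin k_2x}{k_2}\Big),\qquad k_1=\frac{\sqrt5}4,\quad k_2=\frac{\sqrt{37}}4,
\]
and $G,G'\ge0$ for $x\ge0$. Variation of constants gives $v\le v''(0)G'$ and $v'\le v''(0)G''$ on the lap. At $x=2.8$ we have $k_1\sinh k_1x<1.28$ and $k_2\sin k_2x<-1.36$, so $G''(2.8)<0$. The lap therefore ends before $x=2.8$. On $[0,2.8]$ we have $G'\le1.34$, so $v\le0.94u_2$ throughout the lap. The next minimum of $u$ is thus positive, which is impossible for a monotone front.
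\end{proof}

\subsection{Continuation along the Maxwell curve}

\begin{proposition}\label{P:discrete}
The set $\cN$ has no accumulation point in $(\nu_0,\sqrt{15}]$.
\end{proposition}

\begin{proof}
Throughout, $\mu=\mu_M(\nu)$. By Lemma \ref{L:compact}, $\cN$ is closed in $(\nu_0,\sqrt{15}]$. For $\nu\in\cN$, every front tends to the Maxwell roll $P(\nu)$, by Lemma \ref{L:Birkhoff} and Proposition \ref{P:Maxwell}.

Let $\nu_*$ be an accumulation point of $\cN$. Choose an even $i$ so negative that, at $\nu_*$, the points $(a_i,a_{i+1})(\theta)$, $0\le\theta\le2$, lie on the lower half of $\Gamma$ and very close to $P$; see Remark \ref{R:saddle}. For $\nu$ near $\nu_*$, these $\theta$ still belong to $\Omega_i$. Let $\Delta(\theta,\nu)$ be the signed vertical distance from $(a_i,a_{i+1})$ to $\Gamma$. It is an analytic function.

If $\nu\in\cN$ is near $\nu_*$, then the $\Theta$-orbit of $(a_i,a_{i+1})$ increases to $P(\nu)$. It stays near $P(\nu)$, and so $\Delta(\theta,\nu)=0$. By the identity theorem, $\Delta\equiv0$. For all $\nu$ near $\nu_*$, the points $(a_i,a_{i+1})$ therefore lie on $\Gamma$, and by continuity they lie on its lower half. By Remark \ref{R:saddle} they generate monotone fronts, so $\nu\in\cN$.

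The set of accumulation points of $\cN$ is thus open and closed in $(\nu_0,\sqrt{15}]$. By Proposition \ref{P:anchor} it is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:snake}(iii)]
Suppose that $\mu(\ell)\to\mu_*$ along the curve of Proposition \ref{P:curve}. Given $\theta\in\R$, choose $\ell_m\to\infty$ with $\theta(\ell_m)=\theta+2m$. Then $(\theta,\mu(\ell_m),\nu)\in\Omega_{k-2m}$. By Lemma \ref{L:compact}, $a(\theta)$ is a monotone front at $\mu_*$. Since $\theta$ was arbitrary, $(\mu_*,\nu)$ is unpinned, and Proposition \ref{P:onlyMaxwell} gives $\nu\in\cN$. Hence $\mu_-<\mu_+$ when $\nu\notin\cN$.

Any $\mu\in[\mu_-,\mu_+]$ is the limit of $\mu(\ell_m)$ for some $\ell_m\to\infty$. Passing to a subsequence along which $\theta(\ell_m)$ converges modulo $2$, we obtain a monotone front at $\mu$ in the same way.
\end{proof}

\section{Construction of the stable pulses}\label{S:stable}

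Fix $\nu\in(\nu_0,\sqrt{15}]\setminus\cN$. We first find an isolated minimizing front at the Maxwell point, and then glue it to its reflection. The following observation is used twice.

\begin{remark}\label{R:order}
Consider a family of positive solutions of \eqref{E:rec} on $\Z$ that decay at $+\infty$, and suppose that it is closed under $\wedge$. By (R1), any two distinct members are strictly ordered at every site. By \eqref{E:tail}, the order is that of their phases. If the set of phases has no accumulation point in $\R$, then each member is isolated in the family with respect to the $\ell^\infty$ norm.
\end{remark}

\subsection{An isolated minimizing front}

\begin{lemma}\label{L:front}
Let $\mu=\mu_M(\nu)$. Among nonnegative sequences that tend to $P$ at $-\infty$ and to $0$ at $+\infty$, the action $\cW$ has a minimizer $v$. It is isolated in $\ell^\infty$ among the minimizers.
\end{lemma}

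\begin{proof}
By Proposition \ref{P:Maxwell}, the terms of $\cW$ are nonnegative and vanish only at $0$ and $P$. Along a minimizing sequence, the entries are bounded. So is the number of pairs $(a_i,a_{i+1})$ outside fixed small neighborhoods of $0$ and $P$. After passing to a subsequence, these pairs form clusters of bounded length whose mutual distances diverge. One cluster has $P$ on its left and $0$ on its right. Center it by even shifts and pass to the limit. By Fatou's lemma, the limit is a minimizer.

By (R3), minimizers are positive, so they solve \eqref{E:rec}. By (R2), they are closed under $\wedge$. Comparing a minimizer with its shift by two, we see from Remark \ref{R:order} that it is a monotone front. Let $\mathcal K$ be the set of phases of minimizers. It is closed. Indeed, by Lemma \ref{L:compact} and Fatou's lemma, a limit is a monotone front whose action is at most the minimum, and its limit at $-\infty$ must then be $P$.

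Suppose that $\theta$ is an accumulation point of $\mathcal K$. As in the proof of Proposition \ref{P:discrete}, the analytic function $\Delta$ vanishes at the nearby points of $\mathcal K$, and hence identically near $\theta$. So $a(\theta')$ tends to $P$ for all $\theta'$ near $\theta$. The convergence at both ends is exponential, together with the $\theta'$-derivative, so \eqref{E:rec} shows that $\cW(a(\theta'))$ is constant. Thus $\theta$ is an interior point of $\mathcal K$.

It follows that either $\mathcal K=\R$ or $\mathcal K$ has no accumulation point. The first case is excluded because $\nu\notin\cN$, and the lemma follows from Remark \ref{R:order}.
\end{proof}

\subsection{Gluing}

Let $v^N$ be the sequence that equals $v$ for $i\ge-N$ and is even about $i=-N$. Choose $\rho>0$ so small that $4\rho<\min\{P_0,P_1\}$, that $v$ is the only minimizer of Lemma \ref{L:front} within distance $\rho$ of $v$, and that $h>0$ on $[0,2\rho]^2\setminus\{0\}$ for all $\mu$ near $\mu_M$. Define
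\[
\mathcal B_N=\{a\ge0:\ \|a-v^N\|_{\ell^\infty}\le\rho\}.
\]
This set is compact under pointwise convergence, and all but finitely many terms of $\cW$ are nonnegative on it. For $\mu$ near $\mu_M$, the action therefore has minimizers in $\mathcal B_N$, and they tend to zero at $\pm\infty$.

\begin{lemma}\label{L:glue}
There are $\delta>0$ and $N_0$ such that, for $|\mu-\mu_M|<\delta$ and $N\ge N_0$, every minimizer in $\mathcal B_N$ lies within $\rho/2$ of $v^N$. It is a positive solution of \eqref{E:rec}, it is even about $-N$, and it is isolated in $\ell^\infty$ among the minimizers.
\end{lemma}

\begin{proof}
Suppose that the first claim fails along sequences $\mu_m\to\mu_M$ and $N_m\to\infty$, at sites $i_m$. By symmetry we may take $i_m\ge-N_m$. Shift by even integers so that $i_m\in\{0,1\}$, and pass to pointwise limits. The reference sequences converge to some $w$, which is $0$, $P$, or a shift of $v$. The minimizers converge to some $a\ne w$ with $\|a-w\|_{\ell^\infty}\le\rho$.

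Compare each minimizer with the sequence obtained by restoring the reference values on $[-L,L]$. In the limit we find, at $\mu_M$,
\[
\sum_{i=-L-1}^{L}h_i(a_i,a_{i+1})\le\cW(w)+h_{-L-1}(a_{-L-1},w_{-L})+h_L(w_L,a_{L+1}).
\]
The last two terms are bounded, so $\cW(a)<\infty$ and $a-w\to0$ at $\pm\infty$. These two terms then tend to zero as $L\to\infty$, and so $\cW(a)\le\cW(w)$. By the choice of $\rho$, this forces $a=w$, a contradiction.

Minimizers are now positive by (R3), so they solve \eqref{E:rec}. They are closed under $\wedge$ by (R2). A minimizer and its reflection agree at $-N$, so they are equal by Remark \ref{R:order}.

The set of phases of minimizers is closed. Near an accumulation point of this set, the analytic function $u_\theta'''(x_{-N})$ vanishes identically. The nearby $a(\theta)$ are then even solutions in $\mathcal B_N$ with constant action, so they are minimizers. The set of phases would thus be all of $\R$. This is impossible, since $a_{-N}(\theta)\to0$ as $\theta\to-\infty$. Remark \ref{R:order} completes the proof.
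\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{T:stable}]
Let $a$ be a minimizer from Lemma \ref{L:glue}, and let $\varphi=\varphi_N$ be its pulse, centered at $x_{-N}$. It is even, and $(-1)^N\varphi(0)>0$. It has $2N+O(1)$ extrema on its plateau, so $\|\varphi_N\|_{L^2}\to\infty$.

A function that is $H^2$-close to $\varphi$ may have many more extrema than $\varphi$, so we first reduce to a finite-dimensional family. The essential spectrum of $\cE''(\varphi)=-\mathcal L$ is $[\mu,\infty)$. We can therefore choose independent $\chi_1,\dots,\chi_m\in C_c^\infty(\R)$ such that $\cE''(\varphi)$ is coercive on their $L^2$-orthogonal complement. In a small $H^2$ ball about $\varphi$, the energy is strictly convex on each slice
\[
\Big\{u:\ \int(u-\varphi)\chi_j\,dx=\xi_j,\quad1\le j\le m\Big\}.
\]
For small $\xi\in\R^m$, the implicit function theorem gives a unique minimizer $u^\xi$ on the slice. It solves \eqref{E:ODE} outside a fixed compact set, and $u^\xi\to\varphi$ in $H^4$ as $\xi\to0$.

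The tails of $u^\xi$ lie in the local stable and unstable manifolds, and the critical points of $\varphi$ are nondegenerate. For small $\xi$, the critical values of $u^\xi$ therefore alternate in sign, and their amplitudes $a^\xi$ tend to $a$ in $\ell^\infty$. For any $u$ in the slice, Lemmas \ref{L:lap}(i) and \ref{L:glue} give
\[
\cE(u)\ge\cE(u^\xi)\ge\cW(a^\xi)\ge\cW(a)=\cE(\varphi).
\]
If equality holds throughout, then $u=u^\xi$ consists of laps and $a^\xi=a$, so $u$ is a translate of $\varphi$. Thus $\varphi$ is a local minimizer, strict up to translation.

In particular $-\mathcal L\ge0$, so there are no unstable eigenvalues. If $x_*$ were a conjugate point, then the corresponding solution on $(-\infty,x_*]$, extended by zero, would lie in $H^2$ and annihilate this nonnegative form. It would then solve $\mathcal Lv=0$ on $\R$, and so it would vanish identically.

Finally, $\cE$ is analytic on $H^2(\R)$ and $\cE''(\varphi)$ is Fredholm. The {\L}ojasiewicz-Simon inequality $|\cE(u)-\cE(\varphi)|^{1-\vartheta}\le C\|\cE'(u)\|_{H^{-2}}$ therefore holds near $\varphi$, for some $\vartheta\in(0,\frac12]$ \cite{Sim83,Chi03}. At a local minimizer, it implies in the standard way that a solution of \eqref{E:SH} starting sufficiently close stays close, and converges to a critical point with energy $\cE(\varphi)$. By strictness, that critical point is a translate of $\varphi$.
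\end{proof}

\end{document}
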